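\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem*{conj}{Goldberg--Milnor Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\CV}{\mathrm{CV}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On the Goldberg--Milnor conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
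\maketitle

\begin{abstract}
Let $f$ be a rational map with a parabolic cycle. We prove that an arbitrarily small perturbation of $f$ turns the immediate basins of this cycle into attracting basins, while the dynamics on the Julia set stays the same up to topological conjugacy. A polynomial is perturbed to a polynomial. This proves the conjecture of Goldberg and Milnor and extends it to all rational maps. Nothing is assumed about the critical orbits or the other cycles.
\end{abstract}

\section{Introduction}

Let $f:\hC\to\hC$ be a rational map of degree $d\ge2$. Its {\bf Fatou set} is the largest open set on which the iterates of $f$ are normal, and its {\bf Julia set} $J(f)$ is the rest of the sphere. The components of the Fatou set are the {\bf Fatou domains}. A cycle is {\bf parabolic} if its multiplier is a root of unity. Such a cycle lies in $J(f)$ and attracts finitely many cycles of Fatou domains, its {\bf immediate basins}. See \cite{M} for background.

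Two systems $(f,J(f))$ and $(g,J(g))$ are {\bf topologically conjugate} if some homeomorphism $\phi:J(f)\to J(g)$ satisfies $\phi\circ f=g\circ\phi$. Perturbing a parabolic cycle can change the Julia set drastically. Goldberg and Milnor \cite{GM} predicted that there is always a perturbation which does not.

\begin{conj}
Every polynomial $f$ with a parabolic cycle has arbitrarily small perturbations $g$ such that the immediate basins of the cycle become basins of attracting cycles, and $(g,J(g))$ is topologically conjugate to $(f,J(f))$.
\end{conj}

Ha\"issinsky \cite{H2} proved this for geometrically finite polynomials with connected Julia sets. Kawahira \cite{K} and Cui and Tan \cite{CT} treated geometrically finite rational maps. Gao, Gao and Peng obtained it for rational maps with Cantor Julia sets \cite{GGP1}, and then for their class of simple parabolic maps \cite{GGP2}, by means of rigidity theorems. In a related direction, Petersen and Roesch \cite{PR} showed that a quadratic rational map with a fixed point of multiplier $1$ and a connected Julia set is conjugate to a quadratic polynomial on its filled Julia set.

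These results depend on control of the critical orbits, which comes from finiteness or from puzzles. Such control is not available for a general map, which may have Siegel disks, Cremer points, and recurrent critical orbits accumulating on the parabolic cycle. Our main result proves the conjecture in full.

\begin{theorem}\label{thm:main}
Let $f$ be a rational map of degree $d\ge2$, and let $Z$ be a union of parabolic cycles of $f$. For all large $\tau$ there are a rational map $g_\tau$ of degree $d$ and a homeomorphism $\phi_\tau$ of $\hC$ with the following properties.
\begin{itemize}
\item[(1)] $g_\tau\to f$ and $\phi_\tau\to\mathrm{id}$ uniformly as $\tau\to\infty$.
\item[(2)] $\phi_\tau(J(f))=J(g_\tau)$, and $\phi_\tau\circ f=g_\tau\circ\phi_\tau$ on $J(f)$.
\item[(3)] The cycles in $\phi_\tau(Z)$ are repelling. Each cycle of immediate basins of $Z$, of period $m$ say, is mapped by $\phi_\tau$ onto the immediate basin of an attracting cycle of multiplier $e^{-m/\tau}$.
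\item[(4)] $\phi_\tau$ is a conformal conjugation on the Fatou domains which are not attracted to $Z$.
\end{itemize}
If $f$ is a polynomial, then so is $g_\tau$.
\end{theorem}

Thus parabolic cycles produce no new topological dynamics on Julia sets.

\begin{theorem}\label{thm:cor}
Every rational map $f$ of degree $d\geq2$ is topologically conjugate, on its Julia set, to arbitrarily close rational maps without parabolic cycles. If $f$ has a completely invariant simply connected parabolic domain, then $(f,J(f))$ is topologically conjugate to $(P,J(P))$ for a polynomial $P$ of degree $d$.
\end{theorem}

The perturbation comes from a version of the plumbing surgery of \cite{CT}, which is inverse to the parabolic surgery of \cite{H1}. It changes the complex structure, with unbounded dilatation, near every iterated preimage of $Z$. The main difficulty is to show that the affected regions cannot join up to form large sets.

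\begin{theorem}\label{thm:stable}
Let $a\in f^{-1}(Z)\sm Z$. For every $\eps>0$ there is $r>0$ such that all components of $f^{-n}(B(a,r))$, $n\ge0$, have diameter less than $\eps$.
\end{theorem}

If no recurrent critical orbit accumulates on $a$, this is a case of Ma\~n\'e's theorem \cite{Ma}. In general, we show that a pullback can become large only after it has been carried across an annulus around $a$ by a string of returns which do not expand. We then show that such returns are too sparse to cross the annulus. The key is Proposition \ref{prop:scales}, a quantitative form of the absence of wandering domains. Our use of hyperbolic area follows an idea in Ye's proof of Sullivan's theorem \cite{Y}: puncturing a surface at the critical values adds only a bounded amount of area.

Section 2 collects estimates for pullbacks along an orbit. Section 3 proves Proposition \ref{prop:scales}, and Section 4 proves Theorem \ref{thm:stable}. In Section 5 we collapse the preimages of a small neighborhood of $f^{-1}(Z)\sm Z$ at a small cost in energy. Theorems \ref{thm:main} and \ref{thm:cor} are proved in Section 6.

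\section{Pullbacks along an orbit}

We may assume that $\infty\notin J:=J(f)$. Distances $|x-y|$, round disks $B(x,r)$ and norms $|Df|$ refer to a smooth conformal metric on $\hC$ which is Euclidean on a large disk containing $J$. For $D=B(x,r)$ we write $\lambda D=B(x,\lambda r)$. The letters $c,C$ denote positive constants, depending only on $f$ unless otherwise indicated. A {\bf dyadic interval} is an interval $[2^k,2^{k+1})$ with $k\in\mathbb Z$.

Let $\CV$ be the set of critical values of $f$. Then $P_t=\bigcup_{0\le b<t}f^b(\CV)$ is the set of critical values of $f^t$. Let $O$ be the union of two repelling cycles of period at least three. Fix a small $r_0$ such that a set of diameter at most $4r_0$ misses one of these cycles, and such that the preimage under $f$ of a simply connected domain of diameter at most $4r_0$ has simply connected components.

Let $z_j=f^j(z_0)$ be an orbit. The {\bf pullback at $z_j$} of a domain $W\ni z_n$ is the component of $f^{-(n-j)}(W)$ containing $z_j$. Its {\bf time} is $n-j$, and its {\bf degree} is that of $f^{n-j}$ on it. The {\bf branch $z_n\mapsto z_j$} is the corresponding local inverse of $f^{n-j}$. We use three standard estimates.

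\begin{itemize}
\item[(K)] A branch $G$ of $f^{-n}$ on $B(y,r)$, $r\le r_0$, omits a cycle in $O$, so Koebe's theorem applies with uniform constants. We have $r|DG(y)|\le C$, and the image contains $B(G(y),cr|DG(y)|)$. For $\theta\le1/2$, the distortion of $G$ is $1+O(\theta)$ on $B(y,\theta r)$ and at most $C\theta^{-C}$ on $B(y,(1-\theta)r)$.
\item[(D)] Suppose that the pullback of $B(y,r)$, $r\le r_0$, at a preimage $x$ of $y$ is simply connected and has degree at most $N$. Let $W_\theta$ be the pullback of $B(y,\theta r)$ at $x$, where $\theta\le1/2$. Then $W_\theta\supset B(x,c_N\diam W_\theta)$ and $\diam W_\theta\le C_N\theta^{1/N}\diam W_{1/2}$.
\item[(H)] For a finite set $\Lambda\supset O$, let $\rho_\Lambda$ be the hyperbolic density of $\hC\sm\Lambda$. If $\lambda\ne\lambda'$ belong to $\Lambda$ and $|\zeta-\lambda|\le D$, then
\[\rho_\Lambda(\zeta)\ge \frac{c}{D\,\big(1+\big|\log(|\lambda-\lambda'|/D)\big|\big)}.\]
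\end{itemize}

A family of disks has {\bf multiplicity} at most $m$ if no point lies in more than $m$ of them with radii in one dyadic interval. Part (b) below is in the spirit of a lemma of Benjamini and Schramm \cite{BS}.

\begin{lemma}\label{lem:count}
Let $B_i=B(x_i,\delta_i)$, with $x_i\in J$ and $\delta_i\le r_0$, have multiplicity at most $m$. Let $\Lambda\supset O$ be finite.
\begin{itemize}
\item[(a)] At most $Cm\theta^{-2}\#\Lambda$ indices $i$ satisfy $\rho_\Lambda\ge\theta/\delta_i$ on $B_i$.
\item[(b)] For $\kappa\le1/2$ and $K\ge2$, let $\nu_i$ be the largest cardinality of a $\kappa\delta_i$-separated subset of $\Lambda\cap KB_i$. Then $\sum_i\max(\nu_i-1,0)\le CmK^2\log(K/\kappa)\,\#\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Summing a geometric series over the disks in question gives $\sum(\theta/\delta_i)^2\mathbf 1_{B_i}\le Cm\rho_\Lambda^2$. Now integrate. The total hyperbolic area is less than $2\pi\#\Lambda$.

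(b) Order $\Lambda$ so that each point is as far as possible from its predecessors, and let $e(\lambda)$ be this distance, infinite for the first point. For each $r$, the set $\{e\ge r\}$ is $r$-separated, and every point of $\Lambda$ is at distance less than $r$ from it. So $2KB_i$ contains at least $\nu_i-1$ points with $\kappa\delta_i/2\le e<4K\delta_i$. Each point is counted for at most $CmK^2\log(K/\kappa)$ indices.
\end{proof}

For an orbit $(z_j)$ put
\[R_j=\min\big(\{r_0\}\cup\{|z_i-z_j|:0\le i<j\}\big).\]
The next lemma plays the role which the cross-ratio inequality of \'Swi\c atek \cite{S} plays for circle maps.

\begin{lemma}\label{lem:orbit}
There are $\kappa_0>0$ and $N_0$ with the following property. If $z_0\in J$ and $R_n>0$, then for every $j\le n$ the pullback of $B(z_n,\kappa_0R_n)$ at $z_j$ is simply connected, has degree at most $N_0$, and lies in $B(z_j,R_j/10)$.
\end{lemma}

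\begin{proof}
The points $z_0,\dots,z_n$ are distinct. Let $\Lambda$ consist of them and of a cycle $O'\subset O$ missing $B(z_n,r_0)$. Put $X=\hC\sm\Lambda$ and $S=\CV\cup\{z_{n+1}\}$. Then $f$ is a covering over $X\sm S$, and $f^{-1}(X\sm S)\subset X$. Let $e^u$ be the ratio of the hyperbolic metric of $X\sm S$ to that of $X$. By the Schwarz lemma, lifting a curve by $f$ multiplies its length in $X$ by at most the maximum of $e^u$ on the curve.

The function $u$ is nonnegative and subharmonic on $X\sm S$. By the Gauss--Bonnet theorem,
\[2\int_Xu\,dA\le\int_X(e^{2u}-1)\,dA\le2\pi\#S,\]
where $dA$ is the hyperbolic area of $X$. Let $C_j\supset C_j'$ be the standard cusp neighborhoods of $z_j$ of areas $2$ and $1$, with $z_j$ added. The $C_j$ are pairwise disjoint. Call $j$ {\it singular} if $C_j$ meets $S$; there are at most $2d-1$ such indices. For any other $j$, the function $u$ is bounded near $z_j$, and the mean value inequality gives $u_j:=\sup_{C_j'}u\le C\int_{C_j}u\,dA$. Hence $\sum u_j\le C$.

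Let $W_j(\kappa)$ be the pullback of $B(z_n,\kappa R_n)$ at $z_j$. Call it {\it $\ell$-thin} if it is simply connected and each of its points other than $z_j$ lies on a simple loop around the puncture $z_j$ of length at most $\ell$ in $X$. There is $\ell_0$ such that, for $\ell\le\ell_0$, these loops lie in $C_j'\cap B(z_j,R_j/10)$. Put $\ell_1=\ell_0\exp(-\sum u_j)$. For small $\kappa$ the disk $W_n(\kappa)$ is $\ell_1$-thin. We go backwards, assuming that $W_j(\kappa)$ is $\ell$-thin with $\ell\le\ell_0$.

If $j$ is not singular, the pullback of $C_j$ at $z_{j-1}$ is univalent and contains no other point of $\Lambda$. So $W_{j-1}(\kappa)$ is $e^{u_j}\ell$-thin.

If $j$ is singular, then $W_{j-1}(\kappa)$ is simply connected, and it meets $\Lambda$ at most in $z_{j-1}$ and $z_n$. Its degree is at most $N_0:=d^{2d-1}$. So if $\kappa'/\kappa$ is a small constant, an annulus of large modulus in $W_{j-1}(\kappa)$ separates $W_{j-1}(\kappa')$ from $O'$. If $z_n\in W_{j-1}(\kappa')$, this set has diameter at least $R_n$, and therefore $W_{j-1}(\kappa)\supset B(z_n,R_n)$. Then an iterate of $f$ maps $B(z_n,R_n)$ into itself, which is impossible because $z_n\in J$. Thus $W_{j-1}(\kappa')\cap\Lambda=\{z_{j-1}\}$. If $\kappa''/\kappa'$ is a small constant, $W_{j-1}(\kappa'')$ is then $\ell_1$-thin, and we continue with $\kappa''$ in place of $\kappa$. This reduction occurs at most $2d-1$ times.
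\end{proof}

\section{The lengths of univalent chains}

An {\bf $s$-chain of length $n$} is an orbit $(z_j)$ in $J$, with radii $\delta_j=\delta_0|Df^j(z_0)|$, such that
\begin{itemize}
\item[(C1)] $\delta_0\ge s$ and $\delta_n\ge s$; for each $j\le n$ we have $\delta_j\le r_0$, and the branch $z_j\mapsto z_0$ is defined on $B(z_j,\delta_j)$;
\item[(C2)] $|z_i-z_j|\ge\delta_i$ whenever $i<j\le n$ and $\delta_j\le2\delta_i$.
\end{itemize}

\begin{proposition}\label{prop:scales}
For small $s$, the positive lengths of all $s$-chains are contained in at most $(\log 1/s)^C$ dyadic intervals.
\end{proposition}

The lengths themselves can be enormous, because a disk may creep through the gate of an almost parabolic cycle. We show that a chain which outlives many dyadic scales behaves in this way and is accompanied by a critical orbit. That critical orbit is then unavailable to shorter chains.

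Put $E=\log(1/s)$. We write $X\preceq Y$ if $X\le s^{-C}Y$, and $X\approx Y$ if $X\preceq Y\preceq X$. A subscript $A$ means that the exponent may depend on a parameter $A$. The number $s$ is always small compared with such parameters.

Fix an $s$-chain of length $n$. By (C2), the disks $B(z_j,\delta_j)$, $j\le n$, have bounded multiplicity. In particular, at most $C\theta^{-2}$ of them have radius at least $\theta$. Also by (C2),
\begin{equation}\label{eq:earlier}
\delta_i\le\max(\delta_j,|z_i-z_j|)\qquad(i<j\le n).
\end{equation}
The pullback of $B(z_j,\delta_j)$ at $z_0$ has diameter at least $cs$. So Lemma \ref{lem:orbit} and (D) give
\begin{equation}\label{eq:R}
R_j\preceq\delta_j\qquad(j\le n).
\end{equation}

\subsection{An almost periodic stretch}

\begin{lemma}\label{lem:trunc}
Let $c_0$ be a small constant, and let $n'\le n$ be maximal such that $R_j\ge c_0\delta_j$ for all $j\le n'$. Then $n\preceq n'+1$.
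\end{lemma}

\begin{proof}
Suppose $n'<n$. For some $q\geq1$ we have $|z_{j-q}-z_j|<c_0\delta_j$ at $j=n'+1$. By (K), $|z_{j-q}-z_j|<\delta_j/2$ for $n'<j\le n$, and then (C2) gives $\delta_{j-q}<\delta_j/2$. Iterating, we see that $B(z_j,\delta_j)$ meets $\{z_0,\dots,z_{n'}\}$.

Take the least $i$ with $z_i\in B(z_j,2\delta_j)$. By \eqref{eq:earlier} and \eqref{eq:R}, $R_i\preceq\delta_j$. So either $1\preceq\delta_j$, or some point before $z_i$ is at a distance between $2\delta_j$ and $s^{-C}\delta_j$ from $z_j$. In both cases, (H) gives $1/\delta_j\preceq\rho_\Lambda$ on $B(z_j,\delta_j)$, where $\Lambda=O\cup\{z_0,\dots,z_{n'}\}$. Apply Lemma \ref{lem:count}(a).
\end{proof}

\begin{lemma}\label{lem:tube}
Let $\cS\subset[1,n]$ be a set of $M\ge E^3$ powers of two. There are $1\le q\le N_1<N_2\le n$ such that $[N_1,N_2]$ contains at least $cM/E^2$ elements of $\cS$ and
\begin{equation}\label{eq:tube}
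|z_{j-q}-z_j|\preceq\delta_j\qquad(N_1\le j\le N_2).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:trunc}, at most $CE$ elements of $\cS$ exceed $n'$. For $t\le n'$, let $\hat r_t$ be the largest $r$ such that $f^j(B(z_0,r))\subset B(z_j,R_j/10)$ for all $j\le t$. It is nonincreasing in $t$ and at least $cs$. Let $c_*<r_0$ be a small constant, to be fixed at the end. Only boundedly many $j$ have $R_j\ge c_*$. So there are a number $r$ and an interval $I\subset[0,n']$, containing at least $cM/E$ elements of $\cS$, such that
\[r\le\hat r_t\le2r\quad\text{and}\quad R_t<c_*\qquad(t\in I).\]

For $t\in I$, the maps $\zeta\mapsto(f^t(z_0+r\zeta)-z_t)/R_t$ are bounded by $1$ on the unit disk. By Lemma \ref{lem:orbit}, the pullback of $B(z_t,\kappa_0R_t)$ at $z_0$ does not contain $B(z_0,3r)$. By (D), it follows that $f^t(B(z_0,r/2))\supset B(z_t,cR_t)$. So these maps lie in a fixed compact family of nonconstant functions. Consequently,
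\begin{itemize}
\item[$(*)$] $f^t$ maps every disk of radius $\theta r$ in $B(z_0,r/2)$ over a disk of radius $c_\theta R_t$.
\end{itemize}

Put $\Lambda_t=O\cup P_t\cup\{z_0,\dots,z_t\}$, $X_t=\hC\sm\Lambda_t$ and $Y_t=f^{-t}(X_t)$. Then $Y_{t+1}\subset Y_t$, and $f^t:Y_t\to X_t$ is a covering. Call $t$ {\it $\kappa$-sparse} if $\Lambda_t\cap B(z_t,4R_t)$ is covered by $C\log(1/\kappa)$ disks of radius $\kappa R_t$. The disks $B(z_t,R_t)$ have bounded multiplicity. So by Lemma \ref{lem:count}(b), applied to $\Lambda_{2N}$, every interval $[N,2N]\subset I$ contains a $\kappa$-sparse time.

Take such a time $t_2\ge(\max I)/2$, with $\kappa$ a small constant. By $(*)$, there is a disk $D=B(x,c_1r)$ with $2D\subset Y_{t_2}\cap B(z_0,r/2)$. For $t\le t_2$, the hyperbolic density of $Y_t$ at $x$ increases with $t$ and lies between $c$ and $C/s$. Let $\eta$ be a small constant. There is an interval $I'=[N',N_2]\subset I\cap[0,t_2]$, containing at least $cM/E^2$ elements of $\cS$, on which this density changes by a factor at most $e^\eta$.

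Take a $\kappa'$-sparse time $t\in[N',2N']$, where $\kappa'$ is small in terms of $c_1$. By $(*)$, there are a circle $\gamma$ about $z_t$ of radius between $2R_t$ and $3R_t$, and a horizontal segment from $f^t(D)$ to $\gamma$, both at distance at least $\kappa'R_t$ from $\Lambda_t$. Lifting them, we get a path $\alpha$ from $x$ with $f^t(\alpha)\supset\gamma$. Its length in $Y_t$ is at most a constant $L$, independent of $\eta$ and $c_*$.

For $t\le j\le N_2$, the inclusion $Y_j\subset Y_t$ lifts to a self-map of the unit disk which fixes $0$ and has derivative of modulus at least $e^{-\eta}$ there. For small $\eta$, this map is close to a rotation on a large compact set. So $\alpha$ lies in $Y_j$ and has length at most $2L$ there. Hence $f^j(\alpha)$ has length at most $2L$ in $X_j$. This path starts in $B(z_j,R_j/10)$, and $X_j$ omits both $z_j$ and a point at distance $R_j$ from $z_j$. By (H), $f^j(\alpha)\subset B(z_j,C_LR_j)$. Choose $c_*<r_0/C_L$. By the maximum principle and induction on $j$, the map $f^{j-t}$ sends the inside of $\gamma$ into $B(z_j,C_LR_j)$.

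The inside of $\gamma$ contains an earlier point $z_{t-q}$. So \eqref{eq:tube} holds with $N_1=t$, by \eqref{eq:R}.
\end{proof}

\subsection{Translations and critical values}

Fix $q,N_1,N_2$ as in Lemma \ref{lem:tube}, and put $F=f^q$. A time $j$ is {\bf $A$-flat} if $s^{-A}\delta_j\le r_0$ and $|F'-1|\le s^A$ on $B(z_j,s^{-A}\delta_j)$. The chain has {\bf room $K$ on $[i,j]$} if $K\delta_j\le r_0$ and the branch $z_j\mapsto z_i$ is defined on $B(z_j,K\delta_j)$. Here we allow $j>n$. By (K), room $K$ on an interval gives room $cK$ on each subinterval.

\begin{lemma}\label{lem:flat}
For every $A$ there is $C_A$ such that the following holds whenever $s^{-C_A}N_1\le T\le N_2$. Either the chain has room $s^{-A}$ on $[N_1,T]$, or all but at most $s^{-C_A}q$ of the times in $[2T,N_2]$ are $A$-flat.
\end{lemma}

\begin{proof}
Let $K=s^{-A_1}$ with $A_1$ large in terms of $A$, and let $h=q\lceil1/s\rceil$.

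\begin{claim}
For all but $CK^{10}h$ times $t\in[2T,N_2]$, there is $j\in[t-h,t]$ such that the chain has room $cK$ on $[j-q,j]$.
\end{claim}

\begin{proof}
Let $\Lambda=O\cup P_{2h}$. Discard the $t$ with $K\delta_t>r_0$, and those with $\rho_\Lambda\ge K^{-5}/\delta_t$ on $B(z_t,\delta_t)$. Lemma \ref{lem:count}(a) bounds their number. Consider a remaining $t$. If $B(z_t,K\delta_t)$ misses $\Lambda$, take $j=t$. Otherwise it contains some $\lambda\in\Lambda$. By (H), no $\lambda'\in\Lambda$ satisfies $|\log(|\lambda-\lambda'|/\delta_t)|\le2K^3$. Thus
\[\cA=\{\zeta:\ |\log(|\zeta-\lambda|/\delta_t)|<K^3\}\]
is an annulus of very small diameter which misses $\Lambda$. If $|z_t-\lambda|<\delta_t/2$, the branch given by (C1) extends across $\cA$, and again $j=t$ works.

Assume $|z_t-\lambda|\ge\delta_t/2$, so that $z_t\in\cA$. For $t-h\le i\le t$, the pullback $\cA_i$ of $\cA$ at $z_i$ is an unbranched covering of some degree $k_i$, and it misses $O\cup P_q$. Suppose that $k_i\ge K$ for some $i$. Then the lift of $\zeta\mapsto\lambda+(z_t-\lambda)e^\zeta$ to $\cA_i$ is univalent on $|\zeta|<K$, and its derivative at $0$ has norm at least $\delta_i/2$. So $B(z_i,cK\delta_i)$ misses $P_q$, and we take $j=i$.

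Suppose finally that all $k_i<K$. Let $D_i$ be the pullback of $B(\lambda,e^{K^2}\delta_t)$ at $z_i$. We check by backward induction that $D_i$ is a very small Jordan domain, bounded by a curve in $\cA_i$, and has degree $k_i$. If this holds for $i$, then $D_{i-1}$ is a small Jordan domain bounded by a curve in $\cA_{i-1}$. This curve has collars of modulus at least $K$ on both sides. So its diameter, and hence that of $D_{i-1}$, is at most $Ce^{-K}$.

At most $\log_2K$ of the maps $D_{i-1}\to D_i$ are branched. So $F:D_{j-q}\to D_j$ is conformal for some $j\in[t-h+q,t]$. The pullback of $B(\lambda,2K\delta_t)$ at $z_j$ contains $B(z_j,c\delta_j)$, and is surrounded in $D_j$ by an annulus of modulus at least $K/10$. Hence $D_j\supset B(z_j,K\delta_j)$.
\end{proof}

Take $t$ and $j$ as in the claim. Let $H$ be the branch $z_j\mapsto z_{j-q}$, and put $\mu=H'(z_j)$, $\eps=K^{-1/5}$ and $B=B(z_j,K^{1/2}\delta_j)$. On $B$ we have $H'=\mu(1+O(K^{-1/2}))$, and $|H(z_j)-z_j|\preceq\delta_j$. The image of $H$ contains the disk of radius $cK\delta_{j-q}$ about each point of $H(B)$. Together with \eqref{eq:tube}, this shows inductively that $H(z_{j-iq})=z_{j-(i+1)q}$, as long as these points stay in $B$, $j-iq\ge N_1$ and $\delta_{j-iq}\le2\delta_{j-q}$.

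If $|\mu|\ge1+\eps$, then $H(B)\supset B$. So $F(B)\subset B$, which contradicts $z_j\in J$.

If $|\mu|\le1-\eps$, then $H(B)\subset B$. The iterates of $H$ give room $K^{1/2}$ on $[N_1,j]$, and the first alternative holds.

In the remaining case, consider the points $z_{j-iq}$ with $0\le i\le1/(10\eps)$. Their radii differ by factors less than $2$, so by (C2) the points are $\delta_j/2$-separated. Their consecutive differences are $\mu^i(1+O(iK^{-1/2}))(z_{j-q}-z_j)$. So they all lie within $s^{-C}\delta_j/|\mu-1|$ of $z_j$. Comparing areas gives $|\mu-1|\preceq\eps^{1/2}$. Hence
\[|F'-1|\le K^{-1/12}\quad\text{on }B(z_j,K^{1/3}\delta_j).\]
Iterating $F$ there $\lceil1/s\rceil$ times, we get room $K^{1/4}$ on $[j,j+h]$. So the derivative of $f^{t-j}$ is constant up to a factor $1+O(K^{-1/8})$ on $B(z_j,K^{1/8}\delta_j)$. Since $f^{t-j}$ commutes with $F$, the time $t$ is $(A_1/13)$-flat.
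\end{proof}

For $v\in\CV$ and $k\geq0$, let $\ell_k(v)$ be the largest $r\ge0$ such that each $f^b$, $0\le b\le k$, is injective on $B(v,r)$ with image of diameter at most $r_0$. It is nonincreasing in $k$.

\begin{lemma}\label{lem:follow}
Let $A\ge2$ and $s^{-C_A}\le N\le n$, with $C_A$ large. For $t\in[N/2,N]$, let radii $\varrho_t\in[s^{-2}\delta_t,s^{-A}\delta_t]$ be given. For at least nine tenths of these $t$, there is a disk $B=B(z_t,\varrho)$, with $\varrho_t\le\varrho\le2\varrho_t\le r_0$, which has the following property. If $j$ is the least index such that the branch $G:z_t\mapsto z_j$ is defined on $B$, then there are $v\in\CV$ and $y\in B$ with
\begin{itemize}
\item[(1)] $G(y)=v$ and $\delta_t\preceq_A\dist(y,\partial B)$;
\item[(2)] $|z_j-v|\preceq_A\delta_j\preceq_A\ell_{t-j}(v)$ and $|Df^{t-j}(v)|\approx_A\delta_t/\delta_j$;
\item[(3)] $\ell_j(v)\preceq_A\delta_j$, and also $\ell_q(v)\preceq_A\delta_j$ if $N_1<j\le N_2$.
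\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:count}(b) to $O\cup P_N$, with $K=3s^{-A}$ and $\kappa=s^{3A}$. For all but a small fraction of the times $t$, we have $2\varrho_t\le r_0$ and $\nu_t\le2/\kappa$. For these $t$, some closed round annulus $\overline B\sm B^-$ about $z_t$, of width $\kappa\delta_t$ and with radii in $[\varrho_t,2\varrho_t]$, misses $P_N$.

We have $j\ge1$, since otherwise (K) would give $s^{-2}\delta_0\le C$. The branch $z_t\mapsto z_{j-1}$ does not extend to $B$, and hence not to $B^-$. So the pullback of $B^-$ at $z_{j-1}$ contains a critical point $\omega$. Put $v=f(\omega)$. This gives (1), and (2) follows from (K).

For (3) we may assume that $\delta_j$ is below a high power of $s$. Then $z_{j-1}$ is close to $\omega$, and the local form of $f$ at $\omega$ gives
\[c\delta_{j-1}\le|z_{j-1}-\omega|\preceq_A\delta_{j-1}.\]
Let $k\geq1$ satisfy $|z_{j-1-k}-z_{j-1}|\preceq\delta_{j-1}$. By \eqref{eq:R}, some $k<j$ does; if $N_1<j\le N_2$, then $k=q$ does. It follows that $|z_{j-k}-v|\preceq_A\delta_j$, and so $\delta_{j-k}\preceq_A\delta_j$ by \eqref{eq:earlier}. Suppose that $\ell_k(v)/\delta_j$ exceeds a sufficiently high power of $1/s$. By Koebe's theorem, $f^{k-1}(B(v,\ell_k(v)))$ then contains the disk about $z_{j-1}$ of radius $c\,\ell_k(v)\delta_{j-1}/\delta_{j-k}$, and this disk contains $\omega$. That contradicts the injectivity of $f^k$ on $B(v,\ell_k(v))$.
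\end{proof}

\begin{lemma}\label{lem:room}
There is $m$, depending only on $f$, such that for every $A$ the following holds with a suitable $C_A$. If $N_1\le T_0<\dots<T_m\le N_2/2$ and $T_{l+1}\ge s^{-C_A}T_l$ for all $l<m$, then the chain has room $s^{-A}$ on one of the intervals $[2T_l,T_{l+1}]$.
\end{lemma}

\begin{proof}
We may assume that $A$ is large. Put $K=s^{-A-1}$. Choose $A'$ much larger than the exponents which Lemma \ref{lem:follow} produces below, and let ``flat'' mean $A'$-flat. By Lemma \ref{lem:flat}, we may assume that all but $s^{-C_{A'}}q$ times in $[2T_1,N_2]$ are flat. At a flat time $t\le N_2/2$, (C2) and \eqref{eq:tube} show that the step $\Delta_t=|F(z_t)-z_t|$ satisfies
\[\delta_t\le\Delta_t\preceq\delta_t.\]

For $3\le l\le m$, apply Lemma \ref{lem:follow} with $N=T_l$, and with $\varrho_t=K\Delta_t$ at flat times. At least half of the $t\in[T_l/2,T_l]$ are flat and come with data $B,j,v,y$. If $j\le2T_1$ for one of them, we have the required room on $[2T_1,T_2]$. So assume that $j>2T_1$ always. Flatness and \eqref{eq:tube} give $t-j\ge q$. By Lemma \ref{lem:follow}(2) and (3),
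\[\delta_j\approx_A\ell_q(v)\quad\text{and}\quad|z_j-v|\preceq_A\ell_q(v).\]
By (C2), the number of possible values of $j$ is therefore $\preceq_A1$. So we can choose $t=t_l$, with data $B_l,j_l,v_l,y_l$, such that $t_l-j_l\ge2T_{l-1}$. Next choose $0\le k\le T_1$ such that all the times $j_l+k$ are flat. Put
\[x_l=z_{j_l+k},\qquad \Delta(v)=|F(f^k(v))-f^k(v)|,\]
and let $G_l$ be the branch $z_{t_l}\mapsto x_l$ on $B_l$. Thus $G_l(y_l)=f^k(v_l)$.

\begin{claim}
We have $|x_l-f^k(v_l)|\le CK\Delta(v_l)$. Moreover, $|DG_l(z_{t_l})|$ is comparable to $\Delta(v_l)/\Delta_{t_l}$. The constants depend only on $f$.
\end{claim}

\begin{proof}
We omit the index $l$. Let $\zeta$ lie on the segment $[z_t,y]$. By (K), $|G(\zeta)-x|\preceq_A\delta_{j+k}$. Since $j+k$ is flat, the numbers $|F(G(\zeta))-G(\zeta)|$, $\Delta_{j+k}$ and $\Delta(v)$ differ by factors less than $2$. Since $t$ is flat, $|F(\zeta)-\zeta|>\Delta_t/2$.

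Put $b(\zeta)=\min(\Delta_t/2,\dist(\zeta,\partial B))$. The set $G(B(\zeta,b(\zeta)))$ does not contain $F(G(\zeta))$, for otherwise applying $f^{t-j-k}$ would give $|F(\zeta)-\zeta|<\Delta_t/2$. By (K), it follows that $|DG(\zeta)|\le C\Delta(v)/b(\zeta)$. Integration along the segment gives
\[|x-f^k(v)|\le C\Delta(v)(K+C_AE)\le CK\Delta(v).\]
Finally, $F(x)\in G(\frac12B)$ because $\Delta_{j+k}\preceq\delta_{j+k}$ and $A$ is large. So $G(F(z_t))=F(x)$, and (K) gives the estimate for the derivative.
\end{proof}

By the claim, $G_l(\frac12B_l)\supset B(x_l,cK\Delta(v_l))$, while $x_l\in B(f^k(v_l),CK\Delta(v_l))$. If $m$ is large, there are therefore $l$ and $l'\ge l+2$ with $v_l=v_{l'}$ and $x_l\in G_{l'}(\frac12B_{l'})$. Since $\delta_{j_l+k}\le2\Delta(v_l)$, the branch $G_{l'}$ provides room $cK$ on the interval which starts at $j_l+k$ and has length $t_{l'}-j_{l'}-k\ge T_{l+1}$. This interval contains $[2T_l,T_{l+1}]$.
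\end{proof}

\subsection{Counting the scales}

\begin{proof}[Proof of Proposition \ref{prop:scales}]
Let $\cS$ be a finite set of powers of two such that, for each $N\in\cS$, some $s$-chain has length in $[N,2N)$. Fix a large $A$.

If $\#\cS\ge E^4$, take a chain belonging to $\max\cS$. Apply Lemma \ref{lem:tube}, and then Lemma \ref{lem:room} with times $T_l\ge s^{-C_A}$ evenly spaced among the elements of $\cS\cap[N_1,N_2/2]$. We obtain an interval $[T,T']$, with $\min\cS\le T<T'\le\max\cS$, on which the chain has room $s^{-A}$ and which contains at least $c\,\#\cS/E^2$ elements of $\cS$.

Apply Lemma \ref{lem:follow} with exponent $2$ and $N=2T$. We get $t\in[T,2T]$, $j\le t$ and $v\in\CV$. Let $2T\le k\le T'/2$, so that $t\le j+k\le T'$. Because of the room on $[t,T']$, the estimates of Lemma \ref{lem:follow}(2) persist with $j+k$ in place of $t$. In particular $\delta_j\preceq\ell_k(v)\le\ell_j(v)\preceq\delta_j$. Hence
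\begin{equation}\label{eq:escort}
|f^k(v)-z_{j+k}|\preceq\delta_{j+k}\approx\ell_k(v)|Df^k(v)|\qquad(2T\le k\le T'/2),
\end{equation}
with exponents which do not depend on $A$.

Now replace $\cS$ by $\cS\cap[2T,T'/4]$, and repeat with a new chain. Each round divides $\#\cS$ by at most $E^3$. We claim that no critical value occurs in two rounds.

Suppose that $v$ occurs again, for a chain whose data we mark with stars. Its length satisfies $n^*\le T'/2$. For $k=2T^*$, estimate \eqref{eq:escort} holds for both chains. So
\[|z^*_{j^*+k}-z_{j+k}|\preceq\delta_{j+k}\approx\delta^*_{j^*+k}.\]
The first chain has room $cs^{-A}$ on $[j+k,\,j+n^*-j^*]$. If $A$ is large, (K) gives
\[\delta^*_{n^*}\approx\delta_{j+n^*-j^*}\le Cs^A.\]
For large $A$ this contradicts $\delta^*_{n^*}\ge s$.

So there are at most $2d-2$ rounds, and the original set has at most $E^{6d}$ elements.
\end{proof}

\section{Pullbacks at the preimages of parabolic points}

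We recall the local picture at $Z$; see \cite[Section 10]{M} and \cite[Section 2]{CT}. Let $\beta$ be large, and put
\[\Sigma=\{w:\re w\le\beta,\ |\im w|\le\beta\}.\]
For each attracting direction at each point of $Z$, an attracting petal and its two adjacent sepals form a small domain, which an attracting Fatou coordinate $w$ maps conformally onto $\C\sm\Sigma$. Let $\Omega$ be the disjoint union of these domains. We normalize the coordinates so that $w\circ f=w+1$. Then $f(\Omega)\subset\Omega$ and $\overline\Omega\cap J=Z$.

Near $Z$, the complement of $\Omega\cup Z$ consists of {\bf cusps}, one in each repelling direction. In a repelling Fatou coordinate $w^*$, normalized in the same way, each cusp lies in a horizontal half-strip, and $w-w^*$ is smooth and periodic along its two sides. At a point $p\in Z$ with $\nu$ petals, both coordinates have size comparable to $|z-p|^{-\nu}$, and derivative comparable to $|z-p|^{-\nu-1}$.

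Put $Q=f^{-1}(Z)\sm Z$. Fix $a\in Q$ and a small $r$. A point of $B(a,4r)$ which ever returns to $B(a,4r)$ must be mapped by $f$ into a cusp. Hence
\begin{equation}\label{eq:thin}
\text{the set of such points contains no disk of radius }Cr^2.
\end{equation}

Let $\eta=1/20$, and let $C_0\ge3$ be a constant which will be specified in the proof of Theorem \ref{thm:stable}. Let $y\in J\cap B(a,2r)$, and let $s$ be a negative power of two. An {\bf $s$-link to $y$ of time $m\ge1$} is a point $x\in J\cap B(a,3r)$ such that
\begin{itemize}
\item[(L1)] $f^m(x)=y$, $|Df^m(x)|\le C_0$, and the branch $y\mapsto x$ is defined on $B(y,s)$;
\item[(L2)] $\dist(x,P_m)\le s^{1-\eta}$.
\end{itemize}
By \eqref{eq:thin} and (K), condition (L1) alone forces $s\le Cr^2$. The largest disk about $y$ on which the branch is defined has a point of $P_m$ on its boundary. This gives the following fact, for $r$ small in terms of $C'$.
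\begin{itemize}
\item[(L3)] If (L1) holds with some radius $\sigma$ in place of $s$, and $|x-y|\le C'\sigma$, then $x$ is an $s$-link for some $s\ge2^{\lfloor\log_2\sigma\rfloor}$.
\end{itemize}
If there is a link to $y$, let $s(y)$ be the largest $s$ for which there is an $s$-link, and let $m(y)$ be the least time of an $s(y)$-link.

\begin{lemma}\label{lem:links}
For small $r$, every $s$-separated subset of $\{y:s(y)=s\}$ has at most $s^{-1/4}$ points.
\end{lemma}

\begin{proof}
For each $y$ in the subset, take the orbit $x_0,\dots,x_m=y$ of an $s$-link of time $m=m(y)$. Put
\[\delta_j=c_2s\,|Df^j(x_0)|/|Df^m(x_0)|.\]
Here $c_2$ is so small that $\delta_j\le r_0$, that $B(x_j,4\delta_j)$ lies in the pullback of $B(y,s/10)$, and that all iterates up to $f^{m-j}$ have distortion at most $1.1$ on this disk.

We first check that (C2) holds for all pairs $(i,j)\ne(0,m)$. Suppose that it fails, and put $k=j-i<m$. Applying $f^{m-j}$ gives $|x_{m-k}-y|\le2\delta_{m-k}$ and $\delta_m\le3\delta_{m-k}$. The pullback of $B(y,s)$ at $x_{m-k}$ contains $B(x_{m-k},4\delta_{m-k})$. It cannot contain $B(y,s)$, because $y\in J$. So $|x_{m-k}-y|\le s$. By (L3), $x_{m-k}$ is an $s'$-link of time $k$ with $s'\ge s$. This contradicts the definition of $s(y)$ and $m(y)$.

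It follows that $x_0,\dots,x_{m-1}$ is a $cs$-chain. So is $x_i,\dots,x_m$, whenever $i\ge1$ and $|Df^{m-i}(x_i)|\le3$. By Proposition \ref{prop:scales}, the times $m(y)$ lie in $E^C$ dyadic intervals, where $E=\log(1/s)$. Consider the points $y$ with $m(y)\in[N,2N)$, and let $M$ be their number.

Let $\Lambda=O\cup P_{4N}$. By (L2) and (H), $\rho_{O\cup P_m}\ge cs^\eta/(E\delta_0)$ on $B(x_0,\delta_0)$. The map $f^j$ is a covering over $\hC\sm\Lambda$, and $f^{-j}(\Lambda)\supset O\cup P_m$. So the Schwarz lemma gives
\[\rho_\Lambda\ge s^{2\eta}/\delta_j\quad\text{on }B(x_j,\delta_j)\qquad(0\le j<m).\]
There are at least $MN$ of these disks in all. By Lemma \ref{lem:count}(a), some point $\zeta$ lies in at least $cMs^{4\eta}$ of them with radii in one dyadic interval. By (C2), only boundedly many of these belong to the same $y$. We thus get $M'\ge cMs^{4\eta}$ points $y$, each with a disk containing $\zeta$ and a remaining time $t(y)=m(y)-j\ge1$. Since $f^{t(y)}(\zeta)\in B(y,s/10)$, the times $t(y)$ are distinct.

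Let $y',y$ be two of these points, with $g=t(y)-t(y')>0$. Apply $f^{t(y')}$ to the center of the disk of $y$. We get a point $x'\in B(y',s/10)$ on the link orbit of $y$, with
\[f^g(x')=y,\qquad|Df^g(x')|\le3,\qquad g<m(y).\]
In particular, all the differences $g$ are lengths of $cs$-chains. So they lie in $H\le E^C$ dyadic intervals.

Put $d_g(y)=\max(s,\dist(y,P_g))$. The branch $y\mapsto x'$ is defined on $B(y,d_g(y))$, so $d_g(y)\le Cr^2$. The point $x'$ is not an $s'$-link of time $g$ for any $s'\ge s$. So (L2) fails for the largest power of two $s'\le d_g(y)$, which gives
\begin{equation}\label{eq:gain}
d_g(y')\ge d_g(y)^{1-\eta/2}.
\end{equation}
Let $y_0,\dots,y_k$ have increasing times and nondecreasing gaps $g_i=t(y_i)-t(y_{i-1})$. Since $d_g$ is nonincreasing in $g$, \eqref{eq:gain} shows that the numbers $\log(1/d_{g_i}(y_i))\in[1,E]$ grow geometrically. Hence $k\le C\log E$.

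On the other hand, any $(H+1)^k$ of our times contain such a sequence. Indeed, let $t$ be the last of them. For at least $(H+1)^{k-1}$ others, the distance to $t$ lies in one interval $[b,2b)$. Their mutual distances are less than $b$, and we use induction on $k$.

Therefore $M'\le E^{C\log E}$. The total number of points is at most $s^{-1/5}E^{C\log E}\le s^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $L$ be large, and let $r$ be small in terms of $L$. Let $W$ be a component of $f^{-n}(B(a,r^2))$. Choose $z_0\in W$ with $z_n=a$, and put
\[\sigma_j=\sup\{|\zeta-z_j|:\zeta\in f^j(W)\}.\]
We shall prove that $\sigma_0\le CL^{-1/N_0}$.

We walk backwards through the indices, starting from $n$. Suppose that we have reached $j$, and that
\begin{equation}\label{eq:walk}
z_j\in B(a,r),\qquad\sigma_j\le r^{3/2}.
\end{equation}
If no $i<j$ satisfies $|z_i-z_j|<L\sigma_j$, we stop. Lemma \ref{lem:orbit} and (D) then give the required bound.

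Otherwise we move to the largest such $i$. Apply Lemma \ref{lem:orbit} to $z_{i+1},\dots,z_j$. It shows that the pullback $Y$ of $B(z_j,\kappa_0L\sigma_j)$ at $z_i$ is simply connected and has degree at most $dN_0$. Let $Y'$ be the pullback of $B(z_j,\sigma_j)$ at $z_i$. For large $L$, (D) gives $Y\supset B(z_i,\diam Y')$. Since $z_j\in J$, the domain $Y$ cannot contain $B(z_j,L\sigma_j)$. Hence
\[\sigma_i\le\diam Y'\le2L\sigma_j.\]

Call $j$ {\it bad} if $\sigma_i>\sigma_j/2$. The Julia set is uniformly perfect \cite{MR}: the annuli which separate it have bounded modulus. So there is $y\in J\cap B(z_j,\sigma_j)$ at distance at least $c\sigma_j$ from the critical values of $f^{j-i}|_Y$. Let $x\in Y'$ be a preimage of $y$. If $j$ is bad, (D) and the Schwarz lemma give
\[|Df^{j-i}(x)|\le C\sigma_j/\diam Y'\le C_0,\]
which determines $C_0$. Also $|x-y|\le4L\sigma_j$. By (L3), there is a link to $y$, and $\sigma_j\le Cs(y)\le Cr^2$.

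At indices which are not bad, $\sigma$ is at least halved. So the second condition in \eqref{eq:walk} persists. Up to the first bad index, the walk stays within $2Lr^2$ of $a$. From a bad index up to the next one, or to the end of the walk, it stays in the disk $B(y,CL^2s(y))$ for the corresponding $y$.

By Lemma \ref{lem:links}, the union of all the disks $B(y,CL^2s(y))$ is covered by disks whose radii add up to at most
\[CL^2\sum_{s\le Cr^2}s^{3/4}\le CL^2r^{3/2}.\]
So for small $r$, this union misses some circle about $a$ of radius between $r/2$ and $r$. The walk never crosses this circle. Hence \eqref{eq:walk} holds until the walk stops.
\end{proof}

\section{Collapsing the preimages}

\subsection{Nice neighborhoods}

Put $B_\rho=\bigcup_{a\in Q}B(a,\rho)$. A pullback of $B_\rho$ means a component of $f^{-n}(B_\rho)$ for some $n\ge0$, and similarly for other open sets. Let $\rho_0$ be small. By Theorem \ref{thm:stable}, all pullbacks of $B_{2\rho_0}$ are small, and they miss $\Omega\cup Z$. We claim that each of them, say $W$, which has positive time and meets $B(a,2\rho_0)$, satisfies
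\begin{equation}\label{eq:rel}
\diam W\le\dist(W,a)/10.
\end{equation}
Indeed, $f(W)$ lies far inside a cusp. Its iterates are translates in the coordinate $w^*$ until they reach a fixed compact part of the cusps. At that moment the iterate is still a pullback of $B_{2\rho_0}$, hence small. So $f(W)$ has diameter at most $1$ in the coordinate $w^*$, and \eqref{eq:rel} follows.

We now use Rivera-Letelier's construction of nice sets \cite{RL}. Let $\mathcal O_N=\bigcup_{1\le n\le N}f^{-n}(B_{\rho_0})$. Every component of $\mathcal O_N$ lies in a pullback of $B_{2\rho_0}$ of positive time. This follows by induction on $N$, since by \eqref{eq:rel} a component of $B_{\rho_0}\cup\mathcal O_N$ is either a component of $\mathcal O_N$ or a subset of $B_{2\rho_0}$.

For $\rho\le\rho_1:=\rho_0/4$, add to $B_\rho$ all components of $\bigcup_N\mathcal O_N$ which meet it, and fill in the holes. We get an open set $V_\rho$ with simply connected components, such that $B_\rho\subset V_\rho\subset B_{2\rho}$ and
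\begin{equation}\label{eq:nice}
\text{a pullback of $B_{\rho_0}$ of positive time which meets $V_\rho$ is contained in $V_\rho$.}
\end{equation}
So the pullbacks of $V_\rho$ are nested or disjoint, and those of positive time which meet $V_\rho$ are compactly contained in it. They are simply connected, because they are all small.

Let $\omega$ be a critical point whose orbit visits $V_\rho$ at two or more positive times, and let $v_\omega=f^{n_\omega}(\omega)$ be the first such visit. Let $U_\omega$ be the pullback of $V_\rho$ of least positive time which contains $v_\omega$. Denote the union of the $U_\omega$ by $\cU_\rho$, and put $d_1=d^{2d-2}$. Then
\begin{equation}\label{eq:deg}
\text{if $z_n\in V_\rho$ and $z_1,\dots,z_{n-1}\notin\cU_\rho$, the pullback of $V_\rho$ at $z_0$ has degree at most $d_1$.}
\end{equation}
Indeed, if the pullbacks at $z_i$ and $z_{i'}$, $i<i'<n$, both contained $\omega$, then $i+n_\omega<n$, and the pullback at $z_{i+n_\omega}$ would lie in $U_\omega$.

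Put $V^*=V_{\rho_1}$. Fix a compact set $\cK\subset V^*$ which contains $\cU_{\rho_1}\cup B_{\rho_1/2}$ and meets each component of $V^*$ in a closed Jordan domain. By \eqref{eq:deg}, the pullback of $V^*$ along an orbit, from its first visit to $\cK$ at a positive time, has degree at most $d_1$.

\begin{lemma}\label{lem:cover}
There is $C_1$ with the following property. For every $\eps>0$ and every sufficiently small $\rho$, there are $\rho'\in(0,\eps\rho)$ and disks $D_i$ such that
\begin{itemize}
\item[(1)] each set $f^{-n}(B_{\rho'})$, $n\ge0$, is covered by finitely many of the disks $\eps D_i$;
\item[(2)] each $6D_i$ lies in a pullback of $V_\rho$;
\item[(3)] $\sum_{D_i\subset D}\area D_i\le C_1\area D$ for every disk $D$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z_0\in f^{-n}(B_{\rho'})$, and let $j\le n$ be the first time with $z_j\in B_{\rho'}\cup\cU_\rho$. By \eqref{eq:deg}, the corresponding pullback of $V_\rho$ at $z_0$ has degree at most $d_1$. We define domains $X\subset Y$ inside it.

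If $z_j\in B(a,\rho')$, let $X$ and $Y$ be the pullbacks of $B(a,\rho')$ and $B(a,\rho)$ at $z_0$.

If $z_j\in U_\omega$, let $k\ge1$ be the first time with $f^k(v_\omega)\in\cK$. Since $V_\rho\subset\cK$, the set $f^k(U_\omega)$ is a pullback of $V_\rho$. Its diameter tends to $0$ with $\rho$, by Theorem \ref{thm:stable}. The pullback of $V^*$ at $v_\omega$ of time $k$ has degree at most $d_1$, contains $U_\omega$, and lies in $V_\rho$ by \eqref{eq:nice}. Let $Y$ be its further pullback at $z_0$, and let $X$ be that of $U_\omega$.

In both cases $Y$ is a pullback, of degree at most $d_1^2$, of a domain of fixed shape. The image of $X$ is relatively very small and lies in a fixed compact part of that domain. So the hyperbolic diameter of $X$ in $Y$ tends to $0$ as $\rho$ and $\rho'/\rho$ tend to $0$. For each pair $(X,Y)$ choose $x\in X$, and put $D_X=B(x,\dist(x,\partial Y)/6)$. These disks satisfy (1) and (2).

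The set $f^{-1}(\Omega)\cap B(a,\rho/2)$ contains a disk of radius $c\rho$, and likewise for $\rho_1$. Let $\Gamma_X\subset Y$ be a pullback of the relevant disk at bounded hyperbolic distance from $x$. By Koebe's theorem and the Schwarz lemma, $\Gamma_X\subset CD_X$ and $\area\Gamma_X\ge c\area D_X$. An orbit visits $f^{-1}(\Omega)\sm\Omega$ at most once. So a point of $\Gamma_X$ determines the time of $Y$, and leaves at most two choices for $Y$. Each $Y$ carries boundedly many $X$. Hence the sets $\Gamma_X$ have bounded overlap, and (3) follows.
\end{proof}

\subsection{A collapsing map}

\begin{lemma}\label{lem:collapse}
Let finitely many disks $D_i=B(x_i,r_i)$ satisfy condition (3) of Lemma \ref{lem:cover}, and let $\eps$ be small in terms of $C_1$. There is a Lipschitz map $\Pi:\C\to\C$, constant on each $\eps D_i$ and equal to the identity outside $\bigcup3D_i$, such that
\begin{itemize}
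\item[(1)] $|\Pi(z)-z|\le C\eps\max\{r_i:z\in3D_i\}$;
\item[(2)] $\int_D\max(\|D\Pi\|^2-1,0)\le C\eps\area D$ for every disk $D$ whose radius is at least $r_i$ whenever $3D_i$ meets $D$.
\end{itemize}
The constants depend only on $C_1$.
\end{lemma}

\begin{proof}
By (3), the disks $3D_i$ have bounded multiplicity. Order them so that $r_1\le r_2\le\cdots$. Put $\Pi_0=\mathrm{id}$ and $\Pi_i=\pi_i\circ\Pi_{i-1}$. Here $\pi_i$ is the radial map about $\Pi_{i-1}(x_i)$ which collapses the disk of radius $4\eps r_i$, is the identity outside the disk of radius $r_i$, and is affine in the radius in between. It is $(1+5\eps)$-Lipschitz. By induction, $\pi_i$ can affect $\Pi_{i-1}(z)$ only if $z\in2D_i$, and
\[|\Pi_i(z)-z|\le4\eps\sum_{k\le i,\ z\in3D_k}r_k\le C\eps\max\{r_k:k\le i,\ z\in3D_k\}.\]
Let $\Pi$ be the last $\Pi_i$. Then (1) holds.

Let $z\in\eps D_i$. The maps $\pi_k$ with $r_k\le\eps r_i$ move $z$ and $x_i$ by at most $C\eps^2r_i$ in total. At most $C\log(1/\eps)$ of the other maps $\pi_k$, $k<i$, affect either point. So $|\Pi_{i-1}(z)-\Pi_{i-1}(x_i)|\le4\eps r_i$. Thus $\Pi$ is constant on $\eps D_i$.

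Finally, $\|D\Pi\|\le(1+5\eps)^{\chi}$ with $\chi=\sum\mathbf 1_{3D_i}$. Expand $\chi^k$, and order the factors of each term by decreasing radius. Applying (3) $k$ times gives $\int_D\chi^k\le k!\,C^k\area D$. Summing the exponential series proves (2).
\end{proof}

\section{Perturbation of parabolic maps}

\subsection{The model}

Write $\|\xi\|=\max(|\re\xi|,|\im\xi|)$ and $S=\{\re\xi\le1,\ |\im\xi|\le1\}$. Choose a locally bi-Lipschitz homeomorphism $\Psi$ of $\C$ such that
\[\Psi(\xi)=e^{-\xi}\ \text{ on }S,\qquad|\Psi(\xi)|=e^{\|\xi\|}\ \text{ for }\|\xi\|\ge2.\]
For this, extend $\arg\Psi$ linearly along the rest of each square $\|\xi\|=x\ge2$, and then fill in the remaining bounded region.

For $\tau\ge\beta+2$, put $\psi(w)=\Psi(w/\tau)$ and $h(w)=\psi^{-1}(e^{-1/\tau}\psi(w))$. This homeomorphism of $\C$ equals $w+1$ near $\Sigma$ and on $\{\|w\|\le\tau-1\}$. For large $w$, it satisfies $\|h(w)\|=\|w\|-1$.

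Define $\tilde f=f$ outside $\Omega$. On $\Omega$, let $\tilde f$ permute the components as $f$ does, with $w\circ\tilde f=h\circ w$. Then $\tilde f$ is a branched covering of degree $d$, and it is locally quasiregular outside $Z$. It tends uniformly to $f$ as $\tau\to\infty$. In the coordinate $\psi\circ w$, it acts on $\Omega$ as multiplication by $e^{-1/\tau}$.

For a large integer $k$, define a Beltrami coefficient $\mu_k$ as follows. On $\Omega\cap\{\|w\|\le k\}$ it is the coefficient of $\psi\circ w$, and on the rest of $\Omega$ it is $0$. On the iterated preimages of $\Omega$, it is the pullback under the first entry map to $\Omega$. Elsewhere it is $0$. Then $f^*\mu_k=\mu_k$ outside $\Omega$, and
\begin{equation}\label{eq:inv}
\tilde f^*\mu_k=\mu_k\quad\text{outside }\Omega\cap\{\|w\|\ge k\}.
\end{equation}
Let $\varphi_k$ be the quasiconformal map with coefficient $\mu_k$ which fixes $0,1,\infty$. For an annulus $\cA$, put $\md_k\cA=\md\varphi_k(\cA)$. This is the reciprocal of the least Dirichlet energy, in the structure $\mu_k$, of a function equal to $0$ and $1$ on the two complementary components of $\cA$. We use the basic properties of moduli from \cite{LV}.

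On $\Omega$, the coefficient $\mu_k$ vanishes where $w\in\tau S$. The preimages under $f$ of any other point of $\Omega$ lie in $\Omega$ or near $Q$. So for each $\rho'>0$, the dilatation of $\mu_k$ outside
\begin{equation}\label{eq:holes}
\big(\Omega\cap\{\dist(\cdot,Z)<\rho'\}\big)\cup\bigcup_{n\ge0}f^{-n}(B_{\rho'})
\end{equation}
is bounded by a number $K(\tau,\rho')$ independent of $k$. Moreover, $K(\tau,\rho')=1$ when $\tau$ is large in terms of $\rho'$.

\begin{proposition}\label{prop:mod}
\begin{itemize}
\item[(a)] Let $\cA$ be an annulus of finite modulus. Then $\inf_k\md_k\cA>0$ for each $\tau$, and $\liminf_{\tau\to\infty}\inf_k\md_k\cA\ge\md\cA$.
\item[(b)] Fix $\tau$, a point $z\in\hC$ and $M>0$. Every neighborhood of $z$ contains an annulus $\cA$ surrounding $z$ such that $\md_k\cA\ge M$ for all $k$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mu_{k,N}$ be the restriction of $\mu_k$ to the points which enter $\Omega$ within time $N$. The corresponding normalized maps converge uniformly to $\varphi_k$ as $N\to\infty$. So a lower bound on moduli for all $\mu_{k,N}$ gives the same bound for $\mu_k$. For each $\mu_{k,N}$ we need only finitely many disks from Lemma \ref{lem:cover}, so Lemma \ref{lem:collapse} applies.

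(a) Choose a smooth function $u$, equal to $0$ and $1$ near the two complementary components of $\cA$, with energy close to $1/\md\cA$. Take the disks of Lemma \ref{lem:cover}, together with the disks $B(p,\rho)$ for $p\in Z$. Let $\Pi$ be the collapsing map. For small $\eps$, the function $u\circ\Pi$ is still admissible for $\cA$. Its gradient vanishes on the relevant part of the set \eqref{eq:holes}. So by Lemma \ref{lem:collapse}, its energy for $\mu_{k,N}$ is at most
\[K(\tau,\rho')\int|\nabla u|^2(\Pi(\cdot))\,\|D\Pi\|^2\le K(\tau,\rho')\Big(\int|\nabla u|^2+C_u\eps\Big).\]
Both assertions follow.

(b) By Gr\"otzsch's inequality, it is enough to find arbitrarily small annuli around $z$ whose moduli $\md_k$ have a common positive lower bound. There are three cases.

{\it Case 1: $z\notin Z$, and the closure of the orbit of $z$ misses $Q$.} Use the disks from (a), with $\eps$ fixed, and with $\rho$ so small that $z$ lies in none of the disks $6D_i$. If $\zeta\in3D_i$, then $r_i\le|\zeta-z|/3$. Let $u$ equal $0$ on $B(z,t)$ and $1$ outside $B(z,2t)$, with $|\nabla u|\le C/t$. By Lemma \ref{lem:collapse}, $u\circ\Pi$ is admissible for $\{t/2<|\zeta-z|<4t\}$, and its energy is at most $CK(\tau,\rho')$ for all small $t$.

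{\it Case 2: the orbit of $z$ meets $Z$.} We may assume that $z\in Z$, since small annuli can be pulled back by the first iterate which sends $z$ to $Z$. Now use only the disks of Lemma \ref{lem:cover}. The disks $6D_i$ miss $\Omega\cup Z$, so $\Pi$ is the identity on $\Omega$.

Since $w-w^*$ is periodic along the sides of the cusps, $\log\|w\|$ extends across the cusps to a function $u$ on a punctured neighborhood of $z$, with
\[u(\zeta)=-\nu\log|\zeta-z|+O(1),\qquad|\nabla u(\zeta)|\le C/|\zeta-z|.\]
Let $u_t$ be the truncation of $u-t$ to $[0,1]$, for large $t$. Then $u_t\circ\Pi$ is admissible for a round annulus about $z$ whose two radii are comparable to $e^{-t/\nu}$. Its energy outside $\Omega$ is bounded as in Case 1. On $\Omega$ it equals $u_t$, which has bounded energy in the standard structure. It also has bounded energy in the coordinate $\psi$, where $u=\log(\tau\log|\psi|)$. So the energy is bounded independently of $k$, $N$ and $t$.

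{\it Case 3: the orbit of $z$ misses $Z$ and accumulates on $Q$.} For small $\rho$, follow the orbit to its first entry into $V_\rho$, and then to its next visit to $\cK$. By \eqref{eq:nice} and \eqref{eq:deg}, the resulting pullback $Y$ of $V^*$ at $z$ has degree at most $d_1^2$ and lies in a pullback of $V_\rho$. By Theorem \ref{thm:stable}, $\diam Y\to0$ as $\rho\to0$. In each component of $V^*$, fix an annulus which surrounds the component of $\cK$ and has closure disjoint from it. By (a), the moduli $\md_k$ of these annuli are at least some $m_0>0$. The map $Y\to V^*$ is holomorphic for $\mu_k$. So $Y$ contains an annulus around $z$, independent of $k$, with $\md_k\ge m_0/d_1^2$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\tau$. By Proposition \ref{prop:mod}(b) and the normalization, the maps $\varphi_k$ are equicontinuous. Let $\phi=\phi_\tau$ be the uniform limit of a subsequence.

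Suppose that $\phi(x)=\phi(y)$ with $x\ne y$. Two of the points $0,1,\infty$ differ from $\phi(x)$. Join them to $x$ and to $y$ by disjoint arcs. The images of these arcs under $\varphi_k$ have diameters bounded below, and their distance tends to $0$. So the modulus of the annulus between them tends to $0$, contrary to Proposition \ref{prop:mod}(a). Hence $\phi$ is a homeomorphism.

Put $g_\tau=\phi\circ\tilde f\circ\phi^{-1}$. It is the uniform limit of the maps $\varphi_k\circ\tilde f\circ\varphi_k^{-1}$ along the subsequence. By \eqref{eq:inv}, these are holomorphic outside sets which shrink to the finite set $\phi(Z)$. So $g_\tau$ is a rational map of degree $d$. If $f$ is a polynomial, then $g_\tau^{-1}(\infty)=\{\infty\}$, so $g_\tau$ is a polynomial too.

The coordinate $\psi\circ w\circ\phi^{-1}$ is conformal on $\phi(\Omega)$. So a cycle of $m$ components of $\phi(\Omega)$ is attracted to a cycle of $g_\tau$ of multiplier $e^{-m/\tau}$. The full basin of this cycle is the image under $\phi$ of the corresponding parabolic basin of $f$. The boundary of each of these two basins is the respective Julia set. Hence $J(g_\tau)=\phi(J)$. Since $\tilde f=f$ on $J$, we obtain (2).

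Near $Z$, the map $\tilde f$ decreases $\|w\|$ by $1$ on $\Omega$, and increases $\re w^*$ by $1$ on the cusps. So every orbit which starts close to $Z$, but not on it, leaves a fixed neighborhood of $Z$. The cycles in $\phi(Z)$ are thus topologically repelling, and hence repelling \cite[Section 8]{M}. This proves (3). On the Fatou domains not attracted to $Z$, we have $\tilde f=f$ and $\mu_k=0$, which gives (4).

Finally, Proposition \ref{prop:mod}(a) gives $\liminf_{\tau\to\infty}\md\phi_\tau(\cA)\ge\md\cA$ for every annulus $\cA$ of finite modulus. By the arguments above, every sequence $\phi_{\tau_n}$ with $\tau_n\to\infty$ has a subsequence converging uniformly to an orientation-preserving homeomorphism. This limit does not decrease the modulus of any annulus, so it is conformal. It fixes $0,1,\infty$, so it is the identity. Thus $\phi_\tau\to\mathrm{id}$. Since $\tilde f\to f$, also $g_\tau\to f$, and (1) holds.
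\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cor}]
Apply Theorem \ref{thm:main} to the union of all parabolic cycles of $f$, of which there are finitely many. By (2)--(4), the map $g_\tau$ has no parabolic domain, and hence no parabolic cycle.

Let $U$ be a completely invariant simply connected parabolic domain of $f$. In a suitable Riemann coordinate on $\phi_\tau(U)$, the map $g_\tau$ is a Blaschke product of degree $d$ fixing $0$. Remove from $\hC$ a large closed round disk about $0$ in this coordinate. Over the remaining domain, $g_\tau$ is polynomial-like of degree $d$, with Julia set $J(g_\tau)$. By the straightening theorem \cite{DH}, it is quasiconformally conjugate near this set to a polynomial of degree $d$.
\end{proof}

\end{document}
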